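\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{definitions}[prop]{Definitions}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\ad}{\mathrm{ad}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\GR}{GR}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Every non-solvable variety of Lie algebras contains $\mathfrak{sl}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lie algebra over a field of characteristic zero is
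solvable as soon as it satisfies one identity that fails in $\sltwo$.
Hence $\sltwo$ generates the only minimal non-solvable variety, and
there are exactly five varieties of Lie algebras of almost polynomial
growth. The argument takes place in the associative algebra generated
by the adjoint operators. We use the geometric rank of multilinear
forms to show that long products of such operators, taken from a deep
enough ideal, are absorbed by products of bounded length.
\end{abstract}

\maketitle

\section*{Introduction}

By Levi's theorem, a finite dimensional complex Lie algebra is either
solvable or contains $\sltwo$. It is an old problem in the theory of
identities whether the same alternative holds for varieties: must a
variety of Lie algebras of characteristic zero that does not contain
$\sltwo$ be solvable? Equivalently, does every identity that fails in
$\sltwo$ imply solvability? See~\cite{mis92} for the problem,
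and~\cite{bah},~\cite{raz} for the general background.

The best known case is the Engel identity $(\ad_x)^n=0$. Here local
nilpotency is due to Kostrikin~\cite{kos} and nilpotency to
Zelmanov~\cite{zel}, whose proof relies on sandwich elements and Jordan
theory. For other identities, positive answers have been obtained under
additional hypotheses on the variety; see Vais~\cite{vais} for
varieties generated by Lie subalgebras of associative PI algebras, and
Mishchenko~\cite{mis92}. Razmyslov showed that all proper subvarieties
of the variety generated by $\sltwo$ are solvable, and also that there
are non-solvable Engel varieties in every characteristic $p\geq 5$
(see~\cite{raz}). To the best of our knowledge the general case in
characteristic zero has remained open, even if one only asks for local
solvability.

We answer the question in the affirmative, with no restriction on the
identity or on the number of generators (Theorem~\ref{main}). It
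follows that locally solvable varieties are solvable
(Corollary~\ref{equivalent}). It also follows that the five known
varieties of almost polynomial growth are the only ones
(Corollary~\ref{five}), which completes Mishchenko's
classification~\cite{mis90} of the solvable ones. The theorems of
Kostrikin and Zelmanov are not used in the proof.

One step of our proof parallels an idea of Perera and Siles Molina~\cite{ps}.
They study an extension $L\subseteq Q$ of Lie algebras through the
associative algebras $A_Q(L)\subseteq A(Q)$ generated by the adjoint
operators. By commuting these operators past each other, they show that
a product of $s$ of them is absorbed into a fixed subalgebra, at the
price of replacing an ideal by a power that depends on $s$
(\cite[Lemmas 2.4 and 2.5, Corollary 2.6]{ps}). We prove an analogue
for the extensions $Q^{(d)}\subseteq Q$ given by the derived
series. In a minimal counterexample we find $c$ and $e$ such that, for
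every $s$, a product of $s$ adjoint operators from $Q^{(es)}$ is a
linear combination of products of at most $c$ adjoint operators from
$Q$ (Proposition~\ref{absorb}). Relations that are known only for
products of bounded length can then be applied to long products. A
dimension count supplies such relations, and they force solvability.

Section 1 fixes the notation and recalls a growth estimate of
Grishkov and Razmyslov. In Section 2 we show that, in the absence of
$\sltwo$, linear forms of small rank vanish on a term of the derived
series. The convenient notion of rank is that of Kopparty, Moshkovitz
and Zuiddam~\cite{kmz}. Section 3 turns this into a statement about
tensors, by the superalgebra method of Kemer~\cite{kem} and
Zelmanov~\cite{zel} in a form close to Snowden's~\cite{sno}, and
concludes the proof. We include proofs of these known ingredients in
the form in which they are needed.

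\section{Preliminaries}

All algebras are over a field $\Phi$ of characteristic zero, so every
variety is defined by multilinear identities. Until
Theorem~\ref{main} we assume that $\Phi$ is \emph{algebraically closed
and uncountable}.

The derived series of $L$ is $L^{(0)}=L$,
$L^{(d+1)}=[L^{(d)},L^{(d)}]$. The term $L^{(d)}$ is spanned by the
values of the monomial $\delta_d$, where $\delta_0(x_1)=x_1$ and
\begin{equation}\label{delta}
\delta_d(x_1,\dots,x_{2^d})=
\delta_{d-1}([x_1,x_2],\dots,[x_{2^d-1},x_{2^d}]).
\end{equation}

Let $L$ be a subalgebra of a Lie algebra $Q$. As in~\cite{ps}, the
operators $\ad_x\colon Q\to Q$ with $x\in L$ generate an associative
algebra $A_Q(L)$. We filter its unitization by the spaces
\[
M^s_Q(L)=\mathrm{span}\{\ad_{x_1}\cdots\ad_{x_q}\mid
0\leq q\leq s,\ x_i\in L\},
\]
and write $M^s(Q)=M^s_Q(Q)$. Since
$\ad_x\ad_y=\ad_y\ad_x+\ad_{[x,y]}$, reordering a product of $s$ such
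operators changes it by an element of $M_Q^{s-1}(L)$. We shall also use
the standard fact that a multilinear Lie polynomial in
$y_0,\dots,y_m$ is a linear combination of the monomials
\begin{equation}\label{basis}
\ad_{y_{\sigma(1)}}\cdots\ad_{y_{\sigma(m)}}(y_0),\qquad \sigma\in S_m.
\end{equation}

Given a variety $\V$, let $F$ be its free algebra on
$x_1,x_2,\dots$. For a finite set $S$ of indices, $P_S\subseteq F$ is
the space of multilinear elements in the $x_i$ with $i\in S$. We put
$P_n=P_{\{1,\dots,n\}}$ and $c_n=\dim P_n$.

A variety is \emph{minimal non-solvable} if it is not solvable but all
its proper subvarieties are. Every non-solvable variety contains one:
apply Zorn's lemma to the ideals of identities that contain no
$\delta_d$.

\begin{lem}\label{uniform}
Let $\V$ be minimal non-solvable and let $n\geq1$. There is $d\geq1$
such that, for every non-zero $f\in P_n$, the element $\delta_d$ of $F$
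is a linear combination of elements $f(w_1,\dots,w_n)\in P_{2^d}$, where
the $w_i$ are multilinear monomials in disjoint sets of variables.
\end{lem}

\begin{proof}
Let $C_d$ be the set of all $f\in P_n$ for which $\delta_d$ is such a
combination. By the Leibniz rule, the span of the values of $f$ in $F$
is an ideal. Thus $f\in C_d$ exactly when $\delta_d=0$ is a consequence
of $f=0$ in $\V$. The sets $C_d$ therefore increase, and by minimality
their union is $P_n\setminus\{0\}$. Each of them is constructible,
being defined by the equality of the ranks of two matrices whose
entries are polynomials in $f$.

Now an increasing sequence of constructible sets that covers an
algebraic variety $X$ over $\Phi$ is stationary. Indeed, we may assume
that $X$ is irreducible. As $\Phi$ is uncountable, $X$ is not a
countable union of proper closed subsets. So one of the sets is dense,
hence contains a non-empty open set, and induction on the dimension
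applies to its complement.
\end{proof}

The next estimate is due to Grishkov~\cite{gri} and
Razmyslov~\cite{raz}.

\begin{lem}\label{growth}
If $\V$ is not the variety of all Lie algebras, then
$(c_n/n!)^{1/n}\to0$.
\end{lem}

\begin{proof}
By~\eqref{basis}, for some $m\geq1$ the variety satisfies an identity
\begin{equation}\label{rewrite}
\ad_{y_1}\cdots\ad_{y_m}=\sum_{\sigma\neq1}\alpha_\sigma\,
\ad_{y_{\sigma(1)}}\cdots\ad_{y_{\sigma(m)}},
\end{equation}
and $P_{n+1}$ is spanned by the elements $w(x_{n+1})$, where $w$ is a
multilinear word in the letters $\ad_{x_1}<\dots<\ad_{x_n}$.

Suppose that $w$ has a factor $w_1\cdots w_m$ in which each $w_i$
begins with its largest letter, and these first letters decrease. The
left-normed commutator of the letters of $w_i$ is an operator
$\ad_{y_i}$, and $w_i$ is the lexicographically largest word in its
expansion. Hence~\eqref{rewrite} expresses $w$ through smaller words.
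So the words without such a factor suffice to span $P_{n+1}$.

A non-empty multilinear word is uniquely of the form
$w=a_1u_1\cdots a_su_s$, where $a_1<\dots<a_s$ are letters and all
letters of $u_i$ are smaller than $a_i$. Define its height by
$h(w)=1+\max_i h(u_i)$, the empty word having height $0$. If
$h(w)\geq m$, then $w$ has a factor as above. This is clear for $m=1$.
For $m>1$, by induction some $u_i$ equals $pw_2\cdots w_mq$, and we
take $w_1=a_ip$.

Let $E_j(z)$ be the exponential generating function of the multilinear
words of height at most $j$. Such a word amounts to a partition of its
letters into blocks, together with a word of height at most $j-1$ on
each block deprived of its largest letter. Therefore
\[
E_0=1,\qquad E_j(z)=\exp\Big(\int_0^zE_{j-1}(t)\,dt\Big),
\]
and all these functions are entire. The coefficients of
$\sum c_{n+1}z^n/n!$ are bounded by those of $E_{m-1}$, which gives the
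result.
\end{proof}

Multilinear elements of $F$ or of $F\otimes F$ will also be evaluated
on homogeneous elements of superalgebras. This is done with the usual
sign rule: a factor $-1$ appears whenever two odd arguments are
interchanged. The same rule defines the action of $S_N$ on
$L^{\otimes N}$. A \emph{$\V$-superalgebra} is a Lie superalgebra
$L=L_\ev\oplus L_\od$ that satisfies the multilinear identities of $\V$
in this sense. In that case $L_\ev\in\V$, and $\Gamma\otimes L$ is a
$\V$-superalgebra for every Grassmann algebra $\Gamma$. The algebras of
$\V$ are the $\V$-superalgebras with zero odd part. Subalgebras of
superalgebras are always understood to be graded.

Finally, a subalgebra $H$ of finite codimension $r$ in a Lie algebra or
superalgebra $L$ determines the classical filtration
\[
H_j=L\ \ (j<0),\qquad H_0=H,\qquad
H_{j+1}=\{x\in H_j\mid [x,L]\subseteq H_j\}\ \ (j\geq0).
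\]
The Jacobi identity and induction give $[H_i,H_j]\subseteq H_{i+j}$.
For $j\geq0$ the bracket embeds $H_j/H_{j+1}$ into
$\mathrm{Hom}(L/H,H_{j-1}/H_j)$, so that
\begin{equation}\label{codim}
\dim H_j/H_{j+1}\leq r^{j+2}\qquad(j\geq-1).
\end{equation}

\section{Forms of small rank: The bilinear and multilinear cases}

Throughout this section $\V$ is a variety that does not contain
$\sltwo$. By Levi's theorem its finite dimensional algebras are
solvable. Hence Lie's theorem applies to every finite dimensional
representation of an algebra in $\V$. We begin with subalgebras of
finite codimension.

\begin{lem}\label{character}
Let $H$ be a proper subalgebra of finite codimension in $G\in\V$. Then
some non-zero linear form on $G$ vanishes on $[G,G]+H_1$.
\end{lem}

\begin{proof}
Enlarging $H$ enlarges $H_1$, so we may assume that $H$ is maximal. By
Lie's theorem there is $x\notin H$ with $[H,x]\subseteq H+\Phi x$. Then
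$H+\Phi x$ is a subalgebra, and so it equals $G$. By~\eqref{codim}, the
components of the graded algebra $\bigoplus_jH_j/H_{j+1}$ have
dimension at most one. This algebra inherits the multilinear identities
of $G$, and thus belongs to $\V$.

Suppose that there is $y\in H_1\setminus H_2$. Then $h=[x,y]$ lies in
$H_0\setminus H_1$, and therefore $[h,x]\notin H$. In the graded
algebra we obtain
\[
[\bar x,\bar y]=\bar h,\qquad [\bar h,\bar x]=\alpha\bar x,\qquad
[\bar h,\bar y]=\beta\bar y,
\]
with $\alpha\neq0$. The Jacobi identity gives $\beta=-\alpha$, so these
elements span a copy of $\sltwo$, which is impossible. Hence $H_1=H_2$,
that is, $H_1$ is an ideal. The algebra $G/H_1$ has dimension $1$ or
$2$, so it is not perfect.
\end{proof}

The following extends to superalgebras with a subalgebra of finite
codimension the fact that a finite dimensional Lie superalgebra with
solvable even part is solvable (cf.~\cite[Proposition 1.3.3]{kac}).

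\begin{prop}\label{subalgebra}
Let $H$ be a subalgebra of codimension at most $r$ in a
$\V$-superalgebra $L$. Then $L^{(4r^4)}\subseteq H$.
\end{prop}

\begin{proof}
We claim that every subalgebra $M\not\subseteq H$ has a non-zero linear
form that vanishes on $[M,M]+(M\cap H_3)$. Granting this, the dimension
of $(L^{(i)}+H_3)/H_3$ drops at each step for which
$L^{(i)}\not\subseteq H$. Since $\dim L/H_3\leq4r^4$ by~\eqref{codim},
the result follows.

Put $G=M_\ev$. We first reduce to the case in which there is a proper
$G$-submodule $R$ of $M_\od$ that contains $M_\od\cap H_2$. If
$G\subseteq H$, take $R=M_\od\cap H$. Otherwise Lemma~\ref{character},
applied to $G\cap H$, gives a non-zero form $\chi$ on $G$ that vanishes
on $[G,G]+(G\cap H_1)$. If $\chi([M_\od,M_\od])=0$, then $\chi$,
extended by zero on $M_\od$, proves the claim. If not, take
\[
R=\{y\in M_\od\mid \chi([y,M_\od])=0\}.
\]
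This is a $G$-submodule because $\chi([G,G])=0$, and it contains
$M_\od\cap H_2$ because $[H_2,L]\subseteq H_1$.

The module $M_\od/R$ is non-zero and finite dimensional. Lie's theorem
provides a non-zero form $\ell$ on $M_\od$ with $\ell(R)=0$, and a form
$\lambda$ on $G$ with $\lambda([G,G])=0$, such that
\[
\ell([a,y])=\lambda(a)\ell(y)\qquad(a\in G,\ y\in M_\od).
\]
As $[H_3,L]\subseteq H_2$, we have $\lambda(G\cap H_3)=0$. For odd $y$,
the identity $[[y,y],y]=0$ gives $\lambda([y,y])\ell(y)=0$. Both
factors are polynomial functions of $y$, and the second is non-zero. So
the first vanishes identically, and $\lambda([M_\od,M_\od])=0$ by
polarization. If $\lambda\neq0$, then $\lambda$ is the required form.
If $\lambda=0$, then $\ell$ is.
\end{proof}

From now on we write $D(r)=64r^4+1$.

\begin{cor}\label{bilinear}
Let $\tau$ be a linear form on a $\V$-superalgebra $L$. If the bilinear
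form $\tau([x,y])$ has rank at most $r$, then $\tau(L^{(D(r))})=0$.
\end{cor}

\begin{proof}
Let $\tau'$ be the even or the odd component of $\tau$. The form
$\tau'([x,y])$ consists of two of the four parity blocks of
$\tau([x,y])$, so its rank is at most $2r$. By the Jacobi identity,
$H=\{x\mid\tau'([x,L])=0\}$ is a subalgebra, and its codimension is at
most $2r$. Thus $L^{(64r^4)}\subseteq H$, and $\tau'$ vanishes on
$[L^{(64r^4)},L]$.
\end{proof}

To pass from the bracket to the monomials $\delta_d$ we need two notions
of rank for multilinear forms.

\begin{definitions}(\cite{nas},~\cite{kmz}.)
Let $T$ be a multilinear form on $X_1\times\dots\times X_k$, where
$k\geq2$.
\begin{enumerate}[(i)]\itemsep=2mm
\item We call $T$ a \emph{product} if it is the product of two
multilinear forms in complementary non-empty sets of variables. The
\emph{partition rank} $\PR(T)$ is the least number of products whose
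sum is $T$ (possibly $\infty$).
\item If the $X_j$ are finite dimensional, the \emph{geometric rank}
$\GR(T)$ is the codimension in $\prod_{j\neq i}X_j$ of the closed set
\[
W_i=\{(x_j)_{j\neq i}\mid T(x_1,\dots,x_k)=0\text{ for all }x_i\in X_i\}.
\]
In general, $\GR(T)$ is the supremum of the geometric ranks of the
restrictions of $T$ to products of finite dimensional subspaces.
\end{enumerate}
\end{definitions}

Here the dimension of an algebraic set is the largest dimension of its
components, and the empty set has infinite codimension. The next lemma,
taken from~\cite{kmz}, shows in particular that the choice of $i$ is
irrelevant.

\begin{lem}\label{gr}
Let the spaces $X_j$ be finite dimensional, and let $i\neq j$. For
$z\in Z=\prod_{l\neq i,j}X_l$, let $T_z$ be the resulting bilinear form
on $X_i\times X_j$. Then
\begin{equation}\label{grformula}
\codim W_i=\min_{\rho\geq0}\big(\rho+\codim\{z\in Z\mid \rk T_z=\rho\}\big)
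=\codim W_j.
\end{equation}
Moreover, $\GR$ does not increase under restriction to subspaces, and
$\GR(T)\leq\PR(T)$.
\end{lem}

\begin{proof}
Over the locally closed set where $\rk T_z=\rho$, the fibres of the
projection $W_i\to Z$ are subspaces of codimension $\rho$ in $X_j$.
This gives the first equality, and the second follows by symmetry.
Replacing $X_i$ by a subspace can only enlarge $W_i$, whence the
assertion on restrictions. Finally, if $T$ is a sum of $r$ products,
choose in each of them the factor that does not involve $x_i$. The
common zeros of these $r$ forms lie in $W_i$ and include the origin, so
they form a set of codimension at most $r$.
\end{proof}

The inequality $\GR\leq\PR$ then holds in arbitrary dimension too. The
advantage of the geometric rank is that it allows us to remove one
bracket at a time.

\begin{lem}\label{peel}
Let $L$ be a $\V$-superalgebra and let $T$ be a multilinear form on
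$L\times Z_1\times\dots\times Z_s$, where $s\geq1$ and the $Z_i$ are
vector spaces. Suppose that the form $T'(x,y,z)=T([x,y],z)$ has
geometric rank at most $r$. Then so does the restriction of $T$ to
$L^{(D(r))}\times Z_1\times\dots\times Z_s$.
\end{lem}

\begin{proof}
We may assume that $Z=Z_1\times\dots\times Z_s$ is finite dimensional.
For a finite dimensional subspace $X$ of $L$, put
\[
Y_X=\{z\in Z\mid T'_z\text{ has rank at most $r$ on }X\times X\}.
\]
This set is closed, and it has codimension at most $r$
by~\eqref{grformula}. Since $Y_{X+X'}\subseteq Y_X\cap Y_{X'}$ and $Z$
is a noetherian space, there is a smallest set $Y$ among the $Y_X$. For
$z\in Y$, the form $T([x,y],z)$ has rank at most $r$ on the whole of
$L\times L$. By Corollary~\ref{bilinear}, $T(L^{(D(r))},z)=0$ for all
$z\in Y$. As $\codim Y\leq r$, this is the desired conclusion.
\end{proof}

\begin{thm}\label{smallrank}
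Let $\tau$ be a linear form on a $\V$-superalgebra $L$, and let
$d\geq1$. If $\GR(\tau\circ\delta_d)\leq r$, then
$\tau(L^{(dD(r))})=0$.
\end{thm}

\begin{proof}
For $d=1$ this is Corollary~\ref{bilinear}. If $d\geq2$, apply
Lemma~\ref{peel} in turn to each of the $2^{d-1}$ brackets displayed
in~\eqref{delta}. We find that $\tau\circ\delta_{d-1}$, with all its
arguments in $L^{(D(r))}$, has geometric rank at most $r$. The
induction hypothesis for the superalgebra $L^{(D(r))}$ finishes the
proof.
\end{proof}

\section{Tensor relations and the multiplication algebra}

We now construct relations between adjoint operators. They are
truncated Lie analogues of the relations $\sum a_ixb_i=0$ that occur in
Martindale's theory of prime rings~\cite{mar}.

\begin{definition}
Let $\V$ be a variety and let $c\geq0$. A \emph{tensor relation of
order} $c$ is a non-zero element
\[
\kappa=\sum_i f_i\otimes g_i\ \in\
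\bigoplus_{S}P_S\otimes P_{S'}\subseteq F\otimes F
\]
such that, for new variables $z_1,\dots,z_c$, the identities
\[
\sum_i\,[f_i,\ad_{z_1}\cdots\ad_{z_q}(g_i)]=0\qquad(0\leq q\leq c)
\]
hold in $\V$. Here, for some $n\geq1$, the set $S$ runs over the
$n$-element subsets of $\{1,\dots,2n\}$ that contain $1$, and $S'$ is
the complement of $S$.
\end{definition}

For a $\V$-superalgebra $L$, let $\kappa(L)\subseteq L\otimes L$ be the
span of the values of $\kappa$. If $Q\in\V$, the definition says that
\begin{equation}\label{relation}
\sum_i[u_i,\nu(v_i)]=0\quad\text{whenever }
\sum_i u_i\otimes v_i\in\kappa(Q)\text{ and }\nu\in M^c(Q).
\end{equation}

\begin{prop}\label{exist}
A variety that is neither zero nor the variety of all Lie algebras has
tensor relations of every order.
\end{prop}

\begin{proof}
The relations of order $c$ with a given $n$ are the non-zero elements
in the kernel of a linear map from a space of dimension
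$\frac12\binom{2n}{n}c_n^2$ to $\bigoplus_{q=0}^cP_{2n+q}$. Suppose
that all these maps are injective, and put $a_n=c_n/n!$. Comparing
dimensions and dividing by $(2n)!$, we get
\[
a_n^2\leq2(c+1)(2n+c)^c\max_{0\leq q\leq c}a_{2n+q}\qquad(n\geq1).
\]
Start with $n_0=1$, so that $a_{n_0}=1$, and let $n_{j+1}=2n_j+q$ attain
the maximum for $n=n_j$. Then $2^j\leq n_j\leq(c+1)2^j-c$. Hence there
is a constant $C>0$ with
\[
\log a_{n_{j+1}}\geq2\log a_{n_j}-C(j+1)\qquad(j\geq0).
\]
Dividing by $2^{j+1}$ and summing, we obtain
$2^{-j}\log a_{n_j}\geq-2C$. Thus $a_{n_j}^{1/n_j}\geq\exp(-2C)$ for
all $j$, contrary to Lemma~\ref{growth}.
\end{proof}

From here up to Theorem~\ref{main}, we assume that $\V$ is a
\emph{minimal non-solvable variety that does not contain} $\sltwo$. Our
aim is to show that no such variety exists. Fix a tensor relation
$\kappa$, of any order. For a $\V$-superalgebra $L$ and $N\geq2$, put
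\[
J_N(L)=\sum_{\sigma\in S_N}
\sigma\big(\kappa(L)\otimes L^{\otimes(N-2)}\big)\subseteq L^{\otimes N}.
\]
These spaces are preserved by homomorphisms, and
$J_N(L)\otimes L\subseteq J_{N+1}(L)$.

The first step is a simple instance of the principle that tensors
satisfying an equation have bounded partition rank (cf.~\cite{bde}).
For a linear form $\tau$ we write
$(\tau\otimes\tau)(x\otimes y)=\tau(x)\tau(y)$.

\begin{lem}\label{forms}
There is $e\geq1$ with the following property. If $\tau$ is a linear
form on a $\V$-superalgebra $L$ and $(\tau\otimes\tau)(\kappa(L))=0$,
then $\tau(L^{(e)})=0$.
\end{lem}

\begin{proof}
Let $\kappa$ have degree $2n$, and take $d$ as in Lemma~\ref{uniform}.
After renumbering $x_2,\dots,x_{2n}$, we may assume that the component
of $\kappa$ corresponding to $S_0=\{1,\dots,n\}$ is non-zero. Write it
as $\sum_j f_j\otimes g_j$, with the $f_j$ linearly independent and
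$g_1\neq0$. If $\tau$ vanishes on the values of some non-zero element
of $P_n$, then $\tau(L^{(d)})=0$. So assume that this does not happen.

We can then find a tuple $b$ of homogeneous elements with
$\tau(g_1(b))\neq0$. The element $f=\sum_j\tau(g_j(b))f_j$ of $P_n$ is
non-zero. For homogeneous $a_1,\dots,a_n$, the contribution of $S_0$ to
the equation
\[
(\tau\otimes\tau)(\kappa(a_1,\dots,a_n,b))=0
\]
is $\tau(f(a_1,\dots,a_n))$. In particular there must be other sets
$S$, so $n\geq2$. Each of them contains $1$ and has $n$ elements, and
therefore both $S$ and $S'$ meet $S_0$. Once the parities of the $a_i$
are fixed, the contribution of $S$ is thus a sum of at most $c_n$
products. Adding over $S$ and over the parities, we obtain
\[
\PR(\tau\circ f)\leq r_0:=2^n\binom{2n}{n}c_n.
\]

By Lemma~\ref{uniform}, $\delta_d$ is a linear combination of at most
$c_{2^d}$ elements $f(w_1,\dots,w_n)$. For fixed parities of the
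variables, substituting the $w_i$ into a product gives a product again.
Hence
\[
\PR(\tau\circ\delta_d)\leq r:=2^{2^d}c_{2^d}\,r_0.
\]
Neither $d$ nor $r$ depends on $L$ or $\tau$. By Lemma~\ref{gr} and
Theorem~\ref{smallrank}, we may take $e=dD(r)$.
\end{proof}

\begin{lem}\label{powers}
Let $e$ be as in Lemma~\ref{forms}, and let $L$ be a $\V$-superalgebra
of at most countable dimension. If $u\in L^{(e)}$ is homogeneous, then
$u^{\otimes N}\in J_N(L)$ for some $N$.
\end{lem}

\begin{proof}
Write $|x|$ for the parity of $x$, and put $\varepsilon=(-1)^{|u|}$.
Let $B$ be the quotient of the tensor algebra of $L$ by the ideal
generated by $\kappa(L)$ and the elements
\[
x\otimes y-\varepsilon(-1)^{|x||y|}y\otimes x
\qquad(x,y\text{ homogeneous}).
\]
For $N\geq2$, its component of degree $N$ is the largest quotient of the
$S_N$-module $L^{\otimes N}/J_N(L)$ on which transpositions act as
$\varepsilon$. They act in this way on $u^{\otimes N}$. By complete
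reducibility, $u^N=0$ in $B$ if and only if $u^{\otimes N}\in J_N(L)$.

Suppose that $u$ is not nilpotent in $B$. The elements of $L$ of the
parity opposite to that of $u$ have square zero in $B$, and they
commute up to sign with all homogeneous generators. Hence they generate
a nil ideal. The quotient $\overline B$ by this ideal is commutative,
and $u$ is not nilpotent in it. A residue field of
$\overline B[u^{-1}]$ has at most countable dimension over the
uncountable algebraically closed field $\Phi$, so it equals $\Phi$. We
obtain an algebra homomorphism $\tau\colon B\to\Phi$ with
$\tau(u)\neq0$. The linear form that it induces on $L$ contradicts
Lemma~\ref{forms}.
\end{proof}

Next we pass from tensor powers to arbitrary tensors. This is the only
reason for considering superalgebras. The statement is an analogue of
Snowden's theorem that super points detect equivariant
radicals~\cite{sno}, and the observation on Young diagrams appears
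already in~\cite{zel}.

\begin{prop}\label{tensors}
There are $e\geq1$ and $N\geq2$ such that
$(L^{(e)})^{\otimes N}\subseteq J_N(L)$ for every $L\in\V$.
\end{prop}

\begin{proof}
Take $e$ as in Lemma~\ref{forms} and put $k=2^e$. For $0\leq s\leq k$,
consider the following assertion.
\begin{itemize}
\item[$(*_s)$] There is $N\geq2$ such that, for every
$\V$-superalgebra $L$, all homogeneous $\xi_1,\dots,\xi_s\in L$ and all
tuples $\mathbf x_1,\dots,\mathbf x_N$ of $k-s$ even elements of $L$,
\[
\delta_e(\xi_1,\dots,\xi_s,\mathbf x_1)\otimes\dots\otimes
\delta_e(\xi_1,\dots,\xi_s,\mathbf x_N)\in J_N(L).
\]
\end{itemize}
We have to prove $(*_0)$. Assertion $(*_k)$ follows from
Lemma~\ref{powers}, applied to the free $\V$-superalgebras on
$\xi_1,\dots,\xi_k$ for the $2^k$ choices of parities.

Assume that $s\geq1$ and that $(*_s)$ holds with $m$ factors. We prove
$(*_{s-1})$ with $N=m^2$. It is enough to treat the case in which $L$
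is free on homogeneous generators $\xi_1,\dots,\xi_{s-1}$, even
generators $y_1,\dots,y_N$, and the even entries of $(k-s)$-tuples
$\mathbf x_1,\dots,\mathbf x_N$. Put
\[
t_i(y)=\delta_e(\xi_1,\dots,\xi_{s-1},y,\mathbf x_i),\qquad
t=t_1(y_1)\otimes\dots\otimes t_N(y_N).
\]

Let $I\subseteq\{1,\dots,N\}$ have $m$ elements. In a Grassmann algebra
$\Gamma$, choose monomials $\theta_i$ $(i\in I)$ in disjoint non-empty
sets of generators, either all even or all odd. Apply $(*_s)$ in
$\Gamma\otimes L$, with $\xi_s=\sum_{i\in I}\theta_i\otimes y_i$ and
the tuples $\mathbf x_i$ $(i\in I)$. The natural map
$(\Gamma\otimes L)^{\otimes m}\to\Gamma\otimes L^{\otimes m}$ sends
$J_m(\Gamma\otimes L)$ into $\Gamma\otimes J_m(L)$. Taking the
coefficient of $\prod_{i\in I}\theta_i$, we get
\begin{equation}\label{sym}
\sum_{\sigma\in\mathrm{Sym}(I)}\epsilon(\sigma)
\bigotimes_{i\in I}t_i(y_{\sigma(i)})\in J_m(L),
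\end{equation}
where $\epsilon$ is the trivial character if the $\theta_i$ are even,
and the sign character if they are odd. All other signs are independent
of $\sigma$, since the $y_i$ are even.

Now let $S_N$ act on $L$ by the automorphisms that permute the $y_i$,
and hence on $L^{\otimes N}/J_N(L)$. Tensor~\eqref{sym} with the
remaining factors $t_i(y_i)$ and put all factors in their places. This
shows that the class of $t$ is annihilated by the symmetrizer and by
the antisymmetrizer of every $m$-element set $I$. These elements are
permuted by conjugation, so the left ideal $\mathfrak a$ that they
generate in $\Phi S_N$ is two-sided.

A Young diagram with $m^2$ boxes has a row or a column of length at
least $m$. By the branching rule, every simple $S_N$-module contains
the trivial or the sign representation of $S_m$, and so it is not
annihilated by $\mathfrak a$. Therefore $\mathfrak a=\Phi S_N$, and
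$t\in J_N(L)$.
\end{proof}

We can now prove the absorption property announced in the Introduction.
It plays the part that~\cite[Corollary 2.6]{ps} plays for algebras of
quotients.

\begin{prop}\label{absorb}
There are $c,e\geq1$ such that
\[
M^s_Q(Q^{(es)})\subseteq M^c(Q)
\]
for every $Q\in\V$ and every $s\geq1$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{tensors} to a tensor relation $\kappa$ of order
$1$. Let $e$ and $N$ be the resulting numbers, and put $c=N-1$.

Let $L$ be a subalgebra of $Q$. If $\sum u_i\otimes v_i\in\kappa(L)$,
then~\eqref{relation} gives $\sum[u_i,[z,v_i]]=0$ for all $z\in Q$,
that is, $\sum\ad_{u_i}\ad_{v_i}=0$ in $A_Q(L)$. Modulo $M_Q^{N-1}(L)$,
any two factors of a product $\ad_{w_1}\cdots\ad_{w_N}$ can be moved to
the first two places. So the map
\[
L^{\otimes N}\to A_Q(L),\qquad
w_1\otimes\dots\otimes w_N\mapsto\ad_{w_1}\cdots\ad_{w_N},
\]
sends $J_N(L)$, and in particular $(L^{(e)})^{\otimes N}$, into
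$M_Q^{N-1}(L)$. It follows that
\[
M^s_Q(L^{(e)})\subseteq M^{s-1}_Q(L)\qquad\text{for all }s\geq N.
\]
The statement is trivial for $s\leq c$. For $s>c$ it follows by
induction, on taking $L=Q^{(e(s-1))}$.
\end{proof}

The restrictions on $\Phi$ and $\V$ are now lifted.

\begin{thm}\label{main}
Let $\Phi$ be any field of characteristic zero. Every variety of Lie
algebras over $\Phi$ that does not contain $\sltwo(\Phi)$ is solvable.
\end{thm}

\begin{proof}
Such a variety satisfies a multilinear identity $f$ that fails in
$\sltwo(\Phi)$. Both the validity and the failure of a multilinear
identity persist under extension of scalars. It is therefore enough to
show that $f$ defines a solvable variety when $\Phi$ is algebraically
closed and uncountable. If it does not, there is a minimal non-solvable
variety $\V$ with $\sltwo\notin\V$. Let $Q$ be its free algebra of
countable rank.

Take $c$ and $e$ as in Proposition~\ref{absorb}. By
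Proposition~\ref{exist} there is a tensor relation $\kappa$ of order
$c$. Let $e'$ and $N$ be the numbers that Proposition~\ref{tensors}
gives for this relation, and put $L=Q^{(eN)}$. Then
\[
M^N_Q(L)\subseteq M^c(Q)\qquad\text{and}\qquad
(L^{(e')})^{\otimes N}\subseteq J_N(L).
\]
Consider the linear map
\[
\beta\colon L^{\otimes N}\to L,\qquad
w_1\otimes\dots\otimes w_N\mapsto\ad_{w_1}\cdots\ad_{w_{N-1}}(w_N).
\]
Fix two positions $p\neq q$. By~\eqref{basis} with $y_0=w_q$, this
monomial is a linear combination of monomials
\[
\mu\big([w_p,\nu(w_q)]\big),
\]
where $\mu$ and $\nu$ are (possibly empty) products of the operators
$\ad_{w_l}$ with $l\neq p,q$. Here $\nu\in M^N_Q(L)\subseteq M^c(Q)$.
By~\eqref{relation}, each of these monomials vanishes when an element
of $\kappa(L)$ is placed in the positions $p$ and $q$. Thus
$\beta(J_N(L))=0$.

It follows that $\beta$ vanishes on $(L^{(e')})^{\otimes N}$. So
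$L^{(e')}=Q^{(eN+e')}$ is nilpotent and $Q$ is solvable, contrary to
the choice of $\V$.
\end{proof}

We finish with some consequences, all over an arbitrary field of
characteristic zero.

\begin{cor}\label{equivalent}
For a variety $\V$ of Lie algebras, the following are equivalent:
\begin{enumerate}[{\rm (i)}]\itemsep=2mm
\item $\V$ is solvable.
\item Every two-generated algebra in $\V$ is solvable.
\item Every finite dimensional algebra in $\V$ is solvable.
\item $\sltwo\notin\V$.
\end{enumerate}
In particular, $\sltwo$ generates the only minimal non-solvable
variety.
\end{cor}

\begin{proof}
Condition (i) implies (ii) and (iii). Each of these implies (iv), since
$\sltwo$ is simple, finite dimensional and two-generated. The remaining
implication is Theorem~\ref{main}.
\end{proof}

Put $w_1=[x,y]$ and $w_{n+1}=[[w_n,x],[w_n,y]]$. Grunewald,
Kunyavskii, Nikolova and Plotkin~\cite{gknp} used these polynomials to
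characterize solvability in finite dimension. The hypothesis on the
dimension can now be removed.

\begin{cor}
A Lie algebra is solvable if and only if it satisfies the identity
$w_n=0$ for some $n$. Its derived length is then bounded in terms
of $n$.
\end{cor}

\begin{proof}
The values of $w_n$ in $L$ lie in $L^{(n)}$, which gives one
implication. For the other, choose a basis of $\sltwo$ with $[x,y]=h$,
$[h,x]=2x$ and $[h,y]=-2y$. If $w_n(x,y)=\alpha h$, then
$w_{n+1}(x,y)=-4\alpha^2h$. So no $w_n$ is an identity of $\sltwo$, and
Theorem~\ref{main} applies.
\end{proof}

\begin{rem}
The Engel identity also fails in $\sltwo$. A solvable Lie algebra of
characteristic zero that satisfies $(\ad_x)^n=0$ is nilpotent, by a
theorem of Higgins~\cite{hig}. Hence Zelmanov's nilpotency
theorem~\cite{zel} is recovered as a particular case.
\end{rem}

A variety has \emph{almost polynomial growth} if its sequence $c_n$ is
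not polynomially bounded, whereas that of every proper subvariety is.
The variety generated by $\sltwo$ has this property
(\cite{raz},~\cite{dre}), and Mishchenko proved that exactly four
solvable varieties have it (\cite{mis90}; see also~\cite{missurvey}).

\begin{cor}\label{five}
There are exactly five varieties of Lie algebras of almost polynomial
growth: the four solvable ones and the variety generated by $\sltwo$.
\end{cor}

\begin{proof}
By Theorem~\ref{main}, a non-solvable variety of almost polynomial
growth contains the variety generated by $\sltwo$. The growth of the
latter is not polynomial, so the inclusion cannot be proper.
\end{proof}

\end{document}
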